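\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{algpseudocode}
\usepackage{algorithm}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\floatname{algorithm}{Procedure}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\yy}{\mathfrak{y}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\gauss}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\fix}{fix}

\title{On the number of commutative rings compared to the number of cube-zero rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

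\begin{document}

\begin{abstract}
Poonen conjectured that almost every finite commutative ring is local, with residue field $\F_2$ and characteristic $8$. We prove this conjecture. We also give an asymptotic formula for the number $c(p^n)$ of commutative rings of order $p^n$, from which
$$\log_p c(p^n)=\tfrac{2}{27}n^3-\tfrac23n^2+O(n).$$
The proof describes a local ring by a subspace, of the kind that specifies a ring with $\mm^3=0$, and a short list of certificates. It resembles Pendavingh and van der Pol's encoding of a matroid by a stable set.

The same count gives the exact dimension of the Hilbert scheme of $n$ points in $\Aff^d$ when $n$ is large and $d\ge 100n^{3/4}$. The exponent $3/4$ is best possible for the formula obtained.
\end{abstract}

\maketitle

\section{Introduction}

All rings in this paper are commutative with identity, and $c(N)$ is the number of isomorphism classes of rings of order $N$. Following work of Higman~\cite{Higman} and Sims~\cite{Sims} on $p$-groups, and of Kruse and Price~\cite{KrusePrice} on associative rings, Poonen studied the growth of $c(N)$. He conjectured~\cite[Section~11]{Poonen} that
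\begin{equation}\label{eq:conj}
\lim_{x\to\infty}\frac{\#\{\text{local rings of order}\le x\text{ with residue field }\F_2\text{ and characteristic }8\}}{\sum_{N\le x}c(N)}=1.
\end{equation}

Call a local ring $(R,\mm)$ \emph{cube-zero} if $\mm^3=0$. Such rings are easy to build, since multiplication on $\mm$ is a symmetric bilinear map from $\mm/\mm^2$ to $\mm^2$ on which associativity imposes no condition. They also explain the number $8$: in a typical cube-zero ring of order $2^n$, the element $2$ is a minimal generator of $\mm$ and its square is not zero. The difficulty in \eqref{eq:conj} is to show that the other rings are rare.

The best earlier estimate known to us is
\begin{equation}\label{eq:old}
\log_p c(p^n)=\tfrac{2}{27}n^3+O(n^{5/2}).
\end{equation}
It was stated by Poonen with error term $O(n^{8/3})$. Blackburn and McLean~\cite{BlackburnMcLean} repaired a step in the proof and obtained \eqref{eq:old}. Changing $n$ by one changes the main term by only about $\frac29n^2$, so \eqref{eq:old} cannot even decide whether order $2^n$ is more common than order $3\cdot2^{n-1}$. For groups the corresponding obstacle was overcome recently: Li and Qiao~\cite{LiQiao} and Su and Xia~\cite{SuXia} proved that almost all finite groups are $2$-groups of class two. We do not use their results.

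We prove \eqref{eq:conj} in Corollary~\ref{cor:conj}. It follows from Theorem~\ref{thm:rings}, which says that almost all rings of order $p^n$ are cube-zero of characteristic $p^3$ and that, uniformly in $p$,
\begin{equation}\label{eq:formula}
c(p^n)=\bigl(1+O(p^{-n/6})\bigr)\sum_{d=0}^{n-1}\frac{p^d}{|\GL_d(p)|}\gauss{d(d+1)/2}{n-1-d}{p}.
\end{equation}

The method has a parallel in matroid enumeration. Building on \cite{KleitmanWinston} and \cite{BPP}, Pendavingh and van der Pol~\cite{PvdP} compared matroids directly with sparse paving matroids. Their encoding first removes vertices of high degree from a Johnson graph, and pays for each removal with a short local certificate. When only low degrees remain, that fact is itself turned into a saving. What is left at the end is a stable set, which is the same thing as a sparse paving matroid.

We borrow this two-stage layout for an ideal $I$ of a regular local ring. The vertices are the variables, and the degree of a variable is the number of dimensions of $\mm^2/\mm^3$ that are lost without it. A variable of high degree is removed, and its multiplication matrix is recorded. Once all degrees are low, a nonzero triple product has a short certificate which determines many quadratic relations. We record such certificates until the undecided part of $\mm^2$ lies in the socle. The rest of $I$ is then an unconstrained subspace, just as for a cube-zero ring. None of the matroid lemmas applies here, and Lemma~\ref{lem:local} takes their place. Recording the action of a few generators is an idea of Sims, on which the earlier upper bounds also rest. The difference is that a typical cube-zero ring now needs no extra information, and each item recorded for another ring is paid for by a larger saving.

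Our bounds are uniform in the residue field, so they also give dimensions. For fixed $d\ge2$, Brian\c{c}on and Iarrobino~\cite{BrianconIarrobino} showed that $\dim\Hilb^n(\Aff^d)$ has order $n^{2-2/d}$. For $d\ge n/2$, Poonen~\cite{Poonen} determined this dimension up to an error $O(n^{8/3})$. His lower bound comes from families of cube-zero algebras, which had been studied in \cite{IarrobinoEmsalem,Shafarevich}. In Theorem~\ref{thm:hilb} we show that these families give the exact dimension whenever $n$ is large and $d\ge100n^{3/4}$. In particular, we find the exact dimension of the moduli space of based algebras of large rank.

Section~2 collects the algebra we need. Section~3 contains the encoding and both applications, and Section~4 lists what remains open.

\section{Preliminaries}

Implied constants are absolute, $\log$ has base $2$, and $\ell$ denotes length.

\subsection{Ideals and cube-zero ideals}
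Let $(S,\nn)$ be a regular local ring of dimension $d$ with residue field $\F_q$. Put $V=\nn/\nn^2$. The associated graded ring of $S$ is $\Sym V$, so $\nn^2/\nn^3=\Sym^2V$ has dimension
$$D=\binom{d+1}{2}.$$
For an ideal $I\subseteq\nn^2$ of finite colength, put
$$\lambda(I)=\ell(\nn^2/I),\qquad K(I)=(I+\nn^3)/\nn^3\subseteq\Sym^2V.$$
Let $\II_m(S)$ be the set of such ideals with $\lambda(I)=m$. We call $I$ \emph{cube-zero} if $\nn^3\subseteq I$. The map $I\mapsto K(I)$ is a bijection from the cube-zero ideals in $\II_m(S)$ to the subspaces of codimension $m$ in $\Sym^2V$. We measure the distance from this case by
$$\tau(I)=\lambda(\bar I),\qquad\text{where }\bar I=\{f\in\nn^2:\nn f\subseteq I\}.$$
Thus $I\subseteq\bar I$, and $I$ is cube-zero exactly when $\tau(I)=0$.

\subsection{Standard monomials}
Choose generators $x_1,\dots,x_d$ of $\nn$, and order the monomials of each degree lexicographically, with $x_1>\dots>x_d$. The \emph{initial monomial} of a nonzero $f\in S$ is the largest monomial of its initial form in $\Sym V$. Initial monomials are multiplicative. A monomial is \emph{standard} for an ideal $J$ if it is not the initial monomial of an element of $J$. Divisors of standard monomials are standard, and if $J$ has finite colength then it has exactly $\ell(S/J)$ standard monomials.

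For $J\in\II_m(S)$, let $B(J)$ be the set of monomials of degree at least $3$ whose proper divisors are all standard for $J$. The next lemma is a weak form of the Macaulay-type bounds on numbers of generators; compare~\cite{Berman}.

\begin{lemma}\label{lem:gens}
If $J\in\II_m(S)$, then
$$|B(J)|\le m^{3/2},\qquad \ell(\nn^3/\nn J)\le m^{3/2},\qquad \dim J/\nn J\le D+m^{3/2}.$$
\end{lemma}
\begin{proof}
For a monomial $h\ne1$, let $n_h$ count the indices $i$ such that $x_ih$ is standard and $i$ is at most every index occurring in $h$. Each standard monomial of degree at least $2$ is counted once, so $\sum_hn_h=m$.

Write $g\in B(J)$ as $x_ix_jh$, where $i\le j$ and $j$ is at most every index in $h$. Then $x_ih$, $x_jh$ and $x_ix_j$ are standard. For a given $h$ there are therefore at most $\min(n_h^2,m)\le n_h\sqrt m$ choices of $g$. Summing over $h$ gives the first bound.

A monomial of degree at least $3$ that is standard for $\nn J$ lies in $B(J)$, which gives the second bound. The third follows from $\dim J/\nn J=D+\ell(\nn^3/\nn J)-m$.
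\end{proof}

\begin{lemma}\label{lem:chain}
Let $k\le m$ and $J\in\II_k(S)$. At most $q^{(m-k)(D+m^{3/2})}$ members of $\II_m(S)$ are contained in $J$.
\end{lemma}
\begin{proof}
A composition series of $J/I$ leads from $J$ to $I$ in $m-k$ steps. A step from an ideal $J'$ is the choice of a hyperplane in $J'/\nn J'$. Apply Lemma~\ref{lem:gens}.
\end{proof}

\subsection{The local structure of ideals of small degree}
Let $Y$ be a subspace of $V$, and let $Y^2\subseteq\Sym^2V$ be the span of the products of its elements. For $J\in\II_m(S)$ define
$$\deg_J(Y)=\dim\frac{\Sym^2V}{K(J)+Y^2},\qquad \Delta(J)=\max_{Y\subsetneq V}\frac{\deg_J(Y)}{\dim V/Y},$$
with $\Delta(J)=0$ if $V=0$. If $I\subseteq J$, then $\deg_J(Y)\le\deg_I(Y)$.

The name has the following reason. Suppose that $x_{\rho+1},\dots,x_d$ span $Y$, and view the standard monomials of degree $2$ as the edges of a graph on $x_1,\dots,x_d$, with loops allowed. The largest monomial of a nonzero quadratic form involves one of $x_1,\dots,x_\rho$ exactly when the form is not in $Y^2$. Hence $\deg_J(Y)$ is the number of edges that meet $\{x_1,\dots,x_\rho\}$.

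\begin{lemma}\label{lem:local}
Let $J\in\II_m(S)$, let $Y\subseteq V$ have codimension $\rho$, and let $\yy$ be the preimage of $Y$ in $\nn$. Then
$$\dim \nn J/\yy J\le\binom{\rho+2}{3}+d\deg_J(Y)+(\rho+1)m^{3/2}.$$
\end{lemma}
\begin{proof}
Choose the generators so that $x_{\rho+1},\dots,x_d$ span $Y$. The left side is at most $\ell(\nn^3/\yy J)$, so we count the monomials $g$ of degree at least $3$ that are standard for $\yy J$. The ideal $\yy$ contains $x_{\rho+1},\dots,x_d$ and $\nn^2$. Therefore
\begin{enumerate}[(a)]
\item if $x_j\mid g$ and $j>\rho$, then $g/x_j$ is standard for $J$;
\item if $x_ix_j\mid g$, then $g/(x_ix_j)$ is standard for $J$.
\end{enumerate}
If $g$ involves none of $x_1,\dots,x_\rho$, then $g\in B(J)$ by (a). If $\deg g\ge4$ and $x_i\mid g$ for some $i\le\rho$, then $g/x_i\in B(J)$ by (b). By Lemma~\ref{lem:gens}, these two cases give at most $(\rho+1)m^{3/2}$ monomials.

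There are $\binom{\rho+2}3$ cubic monomials in $x_1,\dots,x_\rho$. Every remaining $g$ is cubic and involves variables of both kinds. By (a), it is a variable times an edge that meets $\{x_1,\dots,x_\rho\}$. There are at most $d\deg_J(Y)$ such products.
\end{proof}

\subsection{Gaussian coefficients}
The number of subspaces of codimension $m$ in $\F_q^D$ is $\gauss Dmq$. It is at most $q^{mD}$, and for $0\le m\le D$ we have
\begin{equation}\label{eq:gauss}
q^{m(D-m)}\le\gauss Dmq\le4q^{m(D-m)},\qquad \tfrac14q^{d^2}\le|\GL_d(q)|\le q^{d^2}.
\end{equation}
For $0\le d\le N$ and $d=\frac23N+s$,
\begin{equation}\label{eq:cubic}
\tfrac12d^2(N-d)=\tfrac2{27}N^3-\tfrac12s^2(N+s),\qquad\text{and } N+s\ge\tfrac13N.
\end{equation}
So if a fixed quadratic polynomial in $d$ and $N$ is added to the left side, the maximum over $d$ is attained at $d=\frac23N+O(1)$.

To pass to isomorphism classes we need a fixed-point estimate of a familiar type; see \cite{HelleloidMartin,BLQR} for related bounds. For $g\in\GL_d(p)$, let $r(g)$ be the largest $s$ for which there are vectors $v_i\in V=\F_p^d$ with $v_1,gv_1,\dots,v_s,gv_s$ linearly independent.

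\begin{lemma}\label{lem:rigid}
Let $1\le r\le d/2$.
\begin{enumerate}[(i)]
\item If $r(g)=0$, then $g$ is scalar. At most $p^{4rd}$ elements $g$ have $r(g)<r$.
\item If $r(g)\ge r$, then at most $p^{w(D+1-r(d-2r))}$ subspaces of codimension $w$ in $\Sym^2V$ are $g$-invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $s=r(g)<r$, and let $U$ be the span of the $2s$ vectors. By maximality, each $v\notin U$ has $gv\equiv\mu_vv\pmod U$ for some scalar $\mu_v$. If $v$ and $v'$ are independent modulo $U$, then considering $v+v'$ shows that $\mu_v=\mu_{v'}$. Since $\dim V/U\ge2$, all the $\mu_v$ are equal. So $g$ is a scalar plus a map of rank at most $2s$, and both assertions follow.

(ii) Extend scalars to $\overline{\F}_p$, and let $\nu$ be any scalar. Modulo the ideal $(v_1,\dots,v_r)$ of $\Sym V$ we have $(g-\nu)(v_iy)\equiv(gv_i)(gy)$ for all $y\in V$. These products span a space of dimension at least $r(d-2r)$. Hence $g-\nu$ has at least this rank on $\Sym^2V$.

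An invariant subspace is the kernel of a map $\phi\colon\Sym^2V\to\F_p^w$ with $\phi g=h\phi$. Here $h$ may be taken from a set of representatives of the conjugacy classes of $\GL_w(p)$, of which there are at most $p^w$. Triangularise $h$ over $\overline{\F}_p$ and solve for the coordinates of $\phi$ one at a time. This shows that, for each $h$, the solutions form a space of dimension at most $w(D-r(d-2r))$.
\end{proof}

\section{The number of rings}

\subsection{A procedure for encoding ideals}
Suppose first that $S=\F_q[[x_1,\dots,x_d]]$, and identify $V$ with the space of linear forms. For a subspace $U\subseteq V$, let $S_U$ be the power series subring generated by $U$, with maximal ideal $\nn_U$. For $I\in\II_m(S)$ put $I_U=I\cap S_U$. Then $I_U\subseteq\nn_U^2$, and $S_U/I_U$ is a subring of $S/I$. The quantities $\lambda$, $\deg$ and $\Delta$ of $I_U$ are taken in $S_U$.

Fix in advance a basis $z_1,\dots,z_a$ of a complement of each $U$, and a basis of each ring $S_U/I_U$. Given $I$, extend the latter to a basis of $S/I$. The \emph{local cover} at $z_i$ is the matrix of multiplication by $z_i$ in this basis. It has $n^2$ entries, where $n=1+d+m$.

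Procedure~\ref{proc} has two stages. The first shrinks $U$ for as long as a high degree is present. The second shrinks an ideal $A$ of relations that are still undecided. If $\Delta(I)\le\theta$, then the first stage does nothing. In that case we put $S_V=S$ and allow $S$ to be any regular local ring with residue field $\F_q$.

\begin{algorithm}[ht]
\caption{Encoding an ideal}\label{proc}
\begin{algorithmic}[0]
\State \textbf{Input:} an ideal $I\in\II_m(S)$ and a threshold $\theta>0$
\State \textbf{Output:} $(U,\ZZ,\FF,T)$
\Statex
\State $U\gets V$ \Comment{Stage 1}
\While{$\Delta(I_U)>\theta$}
  \State Choose $Y\subsetneq U$ with $\deg_{I_U}(Y)>\theta\dim(U/Y)$, and set $U\gets Y$
\EndWhile
\State $\ZZ\gets$ the local covers at $z_1,\dots,z_a$, where $a=\dim V/U$
\Statex
\State Replace $(S,\nn,V,I)$ by $(S_U,\nn_U,U,I_U)$ \Comment{Stage 2}
\State $A\gets\nn^2$, and $\FF\gets$ the empty list
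\While{$\nn A\not\subseteq I$}
  \State Choose a nonzero linear form $F$ on $\nn A/\nn^2A$ that vanishes on $I\cap\nn A$
  \State $Y\gets\{x\in V:F(xA)=0\}$, and append $(Y,F)$ to $\FF$
  \State $A\gets\{f\in A:F(\nn f)=0\}$
\EndWhile
\State $T\gets$ the subspace $I/\nn A$ of $A/\nn A$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the procedure}

\begin{claim}\label{cl:stage1}
At the end of Stage~1 we have $\Delta(I_U)\le\theta$ and $\lambda(I_U)\le m-\theta a$. The ideal $I$ is determined by $U$, $I_U$ and $\ZZ$.
\end{claim}
\begin{proof}
Consider a step from $U$ to $Y$. The space $\nn_Y^2/I_Y$ embeds in $\nn_U^2/I_U$, and it maps to zero in the quotient $\Sym^2U/(K(I_U)+Y^2)$. Hence
$$\lambda(I_Y)\le\lambda(I_U)-\deg_{I_U}(Y)<\lambda(I_U)-\theta\dim(U/Y).$$
Summing over the steps gives the bound on $\lambda(I_U)$. The bound on $\Delta$ is the stopping rule.

The ring $S/I$ is spanned by the products $z^\alpha b$, where $z^\alpha$ is a monomial in $z_1,\dots,z_a$ and $b\in S_U/I_U$. Their coordinates can be computed from $\ZZ$. For $y\in U$ we have $y\cdot z^\alpha b=z^\alpha(yb)$, and $yb$ is known from $I_U$. So the matrix of every element of $V$ is known, and $I$ is the annihilator of the resulting $S$-module.
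\end{proof}

In the rest of this subsection, $S$, $d$, $I$ and $m$ refer to the ring and ideal on which Stage~2 runs. Its step is in the spirit of an argument of Thompson~\cite{Thompson} for $p$-groups: the two kernels of a bilinear form have the same codimension.

\begin{claim}\label{cl:stage2}
Each pass of Stage~2 records a subspace $Y$ of some codimension $\rho\ge1$, and increases $\lambda(A)$ by exactly $\rho$. The ideal $A$ always contains $\bar I$, and equals $\bar I$ at the end. The ideal $I$ is determined by $(\FF,T)$.
\end{claim}
\begin{proof}
If $\nn A\not\subseteq I$, then $\nn A/(I\cap\nn A)$ is a nonzero finitely generated module. By Nakayama's lemma it maps onto $\F_q$, so $F$ exists.

The bilinear form $(x,f)\mapsto F(xf)$ on $V\times A/\nn A$ is nonzero, because the products $xf$ span $\nn A/\nn^2A$. Let $\rho$ be its rank. Its left kernel is $Y$, and its right kernel is the image of the new $A$. Both have codimension $\rho$. The new $A$ contains $\nn$ times the old one, so it is an ideal.

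If $f\in\bar I\subseteq A$, then $\nn f\subseteq I\cap\nn A$, so $f$ survives the pass. Thus $A\supseteq\bar I$ throughout, and the loop stops. At that point $\nn A\subseteq I$, which means that $A=\bar I$. Finally, $\FF$ determines the successive ideals $A$, and $I$ is the preimage of $T$ in the last one.
\end{proof}

The next claim is where low degree is used. An arbitrary step that increases $\lambda(A)$ by $\rho$ can be chosen in about $q^{\rho d^2/2}$ ways. A step of Stage~2 has far fewer options.

\begin{claim}\label{cl:cheap}
Let $d$ be sufficiently large and $m^{3/2}\le d^2/500$, and consider inputs $I\in\II_m(S)$ with $\Delta(I)\le d/50$. For a given current ideal $A$ and a given $\rho$, at most $q^{\rho d^2/5}$ pairs $(Y,F)$ with $\dim V/Y=\rho$ can be recorded.
\end{claim}
\begin{proof}
There are at most $q^{\rho d}$ choices of $Y$. Since $I\subseteq A$, we have $\lambda(A)\le m$, and any $Y$ that occurs satisfies $\deg_A(Y)\le\rho d/50$. The form $F$ vanishes on $\yy A$, where $\yy$ is the preimage of $Y$ in $\nn$. By Lemma~\ref{lem:local}, the number of pairs is at most $q^E$, where
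$$E=\rho d+\binom{\rho+2}3+\frac{\rho d^2}{50}+2\rho m^{3/2}\le\rho d^2\left(\frac16+\frac1{50}+\frac1{250}+O(1/d)\right)\le\frac{\rho d^2}5.$$
Here we used $\rho\le d$.
\end{proof}

\subsection{Bounding the number of ideals}
By \eqref{eq:gauss}, the number of cube-zero ideals in $\II_m(S)$ is within a factor $4$ of $q^{m(D-m)}$. We compare all other ideals with this number.

\begin{lemma}\label{lem:low}
Let $d$ be sufficiently large, $m^{3/2}\le d^2/500$ and $\tau\ge1$. At most $q^{m(D-m)-\tau d^2/4}$ ideals $I\in\II_m(S)$ have $\Delta(I)\le d/50$ and $\tau(I)=\tau$. In total, at most $5q^{m(D-m)}$ ideals in $\II_m(S)$ have $\Delta(I)\le d/50$.
\end{lemma}
\begin{proof}
Run Stage~2. By Claim~\ref{cl:stage2}, the recorded codimensions form a composition of $\tau$. So by Claim~\ref{cl:cheap} there are at most $2^\tau q^{\tau d^2/5}$ possible lists $\FF$.

Given $\FF$, the subspace $T$ has codimension $m-\tau$ in $A/\nn A$. This space has dimension at most $D+\tau^{3/2}$ by Lemma~\ref{lem:gens}. So there are at most $4q^E$ choices of $T$, where
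$$E=(m-\tau)(D+\tau^{3/2}-m+\tau)\le m(D-m)-\tau(D-2m-m^{3/2}).$$
For large $d$ we have $D-2m-m^{3/2}-d^2/5-3\ge d^2/4$, which gives the first bound. For the second, sum over $\tau\ge1$ and add the cube-zero ideals.
\end{proof}

\begin{theorem}\label{thm:ideals}
There is an absolute constant $d_0$ with the following property. Let $S$ be a regular local ring of dimension $d\ge d_0$ with residue field $\F_q$. Suppose that
\begin{enumerate}[(i)]
\item $S=\F_q[[x_1,\dots,x_d]]$ and $m\le d^{4/3}/100$, or
\item $m\le d$.
\end{enumerate}
Then for every integer $t$ with $1\le t\le d/100$,
$$\#\{I\in\II_m(S):\tau(I)\ge t\}\le q^{m(D-m)-td^2/5}.$$
In particular, the other ideals number at most $q^{-d^2/5}$ times the cube-zero ones.
\end{theorem}
\begin{proof}
Put $\theta=d/100$. In both cases $m^{3/2}\le d^2/1000$. By Lemma~\ref{lem:low}, at most $2q^{m(D-m)-td^2/4}$ ideals have $\Delta(I)\le\theta$ and $\tau(I)\ge t$. Since $td^2/4\le d^3/400$, it suffices to prove that
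\begin{equation}\label{eq:high}
\#\{I\in\II_m(S):\Delta(I)>\theta\}\le q^{m(D-m)-d^3/400}.
\end{equation}

In case (i), run Stage~1 and put $L=m-\lambda(I_U)$. We have $a\ge1$, and $L\ge\theta a$ by Claim~\ref{cl:stage1}. Hence $a\le100m/d\le d^{1/3}$. The dimension $d-a$ of $S_U$ is therefore large enough for Lemma~\ref{lem:low} to apply to $I_U$. For given $U$ and $L$, the number of possible $I_U$ is at most
$$5q^{(m-L)(D-m+L)}\le5q^{m(D-m)-L(D-2m)}\le5q^{m(D-m)-ad^3/300}.$$
There are at most $q^{ad+an^2}\le q^{2ad^{8/3}}$ choices of $U$ and $\ZZ$, as $n=1+d+m\le d^{4/3}$. These data determine $I$. Summing over the at most $dm$ pairs $(a,L)$ gives \eqref{eq:high}.

In case (ii), choose $Y$ of codimension $a\ge1$ with $L:=\deg_I(Y)>\theta a$. Since $L\le m\le d$, we have $a<100$. Let $J$ be the cube-zero ideal with $K(J)=K(I)+Y^2$. Then $I\subseteq J$ and $\lambda(J)=L$. As $\dim\Sym^2V/Y^2\le ad$, there are only $q^{O(d^2)}$ possible pairs $(Y,J)$. By Lemma~\ref{lem:chain}, each accounts for at most
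$$q^{(m-L)(D+m^{3/2})}\le q^{m(D-m)-d^3/200+O(d^{5/2})}$$
ideals $I$. Again \eqref{eq:high} follows.
\end{proof}

\subsection{The typical finite ring}
Let $(R,\mm)$ be a local ring of length $n$ with residue field $\F_q$ of characteristic $p$. Put $d=\dim\mm/\mm^2$ and $m=n-1-d$. By Cohen's theorem, $R$ is an algebra over the ring $W$ of Witt vectors of $\F_q$.

Let $x_1,\dots,x_d$ be any generators of $\mm$. The associated graded ring of $R$ has a basis of $n$ monomials that is closed under taking divisors. Every element of $R$ is a combination of these monomials with Teichm\"uller coefficients. In particular $p=f(x_1,\dots,x_d)$ for such a combination $f$, without constant term. The ring
$$S_f=W[[x_1,\dots,x_d]]/(p-f)$$
is regular of dimension $d$, its maximal ideal is generated by the $x_i$, and $R=S_f/I$ with $I\in\II_m(S_f)$.

Each monomial in the basis, other than $1$, is a variable times an earlier one. So there are at most $n^{2n}q^n=q^{O(n^{3/2})}$ possible $f$. By Lemma~\ref{lem:chain}, the number of rings with given $q$, $n$ and $d$ is at most
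\begin{equation}\label{eq:crude}
q^{mD+O(n^{5/2})}.
\end{equation}

\begin{lemma}\label{lem:classes}
Let $n$ be large, $0.6n\le d\le0.8n$ and $m=n-1-d$, and put $M=p^d\gauss Dmp$. The number of isomorphism classes of local rings of order $p^n$, residue field $\F_p$ and embedding dimension $d$ is
$$\bigl(1+O(p^{-n/6})\bigr)\frac M{|\GL_d(p)|}.$$
All but a fraction $O(p^{-n/6})$ of them are cube-zero of characteristic $p^3$.
\end{lemma}
\begin{proof}
A \emph{labelled ring} is such a ring together with an isomorphism $V=\F_p^d\to\mm/\mm^2$, taken up to isomorphism. It determines the kernel $K$ of $\Sym^2V\to\mm^2/\mm^3$, and the class $v\in V$ of the element $p$. The group $G=\GL_d(p)$ acts on labelled rings, and its orbits are the isomorphism classes. If $g\in G$ fixes a labelled ring, then $gK=K$ and $gv=v$.

We first count labelled rings. Each is determined by a pair $(f,I)$ as above, with $K(I)=K$. Since $m\le d$, Theorem~\ref{thm:ideals} shows that at most $p^{-n^2/20}M$ of them are not cube-zero.

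A cube-zero labelled ring with $v\ne0$ is the quotient of $\Z_p[[x_2,\dots,x_d]]$ by a cube-zero ideal, where $p,x_2,\dots,x_d$ lift a basis of $V$ that starts with $v$. It is determined by $(v,K)$, and every such pair occurs. Its characteristic is $p^3$ unless $v^2\in K$, and this happens for at most a fraction $p^{-m}$ of the subspaces $K$. A cube-zero labelled ring with $v=0$ is determined by $K$ and the element $p\in\mm^2=\Sym^2V/K$. So there are at most $p^{m-d}M$ of those.

Thus there are $(1+O(p^{-n/6}))M$ labelled rings, and all but $O(p^{-n/6})M$ are cube-zero of characteristic $p^3$. Let $\fix(g)$ be the number of labelled rings fixed by $g$. By the orbit-counting formula, it remains to show that
\begin{equation}\label{eq:fix}
\sum_{g\ne1}\fix(g)=O(p^{-n/6})M.
\end{equation}

By Lemma~\ref{lem:rigid}, at most $p^{48d}$ elements have $r(g)<12$. The rings that are not cube-zero contribute at most $p^{48d-n^2/20}M$ to these terms. A scalar $g\ne1$ fixes only rings with $v=0$, so the scalars fix at most $p^{1+m-d}M\le p^{-n/5}M$ cube-zero rings in total. By Lemma~\ref{lem:rigid}(ii) with $r=1$, a nonscalar $g$ fixes at most
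$$2p^d\,p^{m(D-d+3)}\le2p^{-m(d-m-3)}M\le p^{-n^2/20}M$$
cube-zero rings. So the terms with $r(g)<12$ satisfy \eqref{eq:fix}.

Now let $r(g)\ge12$. By Theorem~\ref{thm:ideals}, at most $p^{-2d^2+O(n^{3/2})}M$ pairs $(f,I)$ have $\tau(I)\ge10$. Suppose that $\tau(I)\le9$. Since $\nn\bar I\subseteq I$, Lemma~\ref{lem:gens} gives
$$u:=\ell(\mm^3)\le\ell(\nn^3/\nn\bar I)\le27.$$
The invariant subspace $K$ has codimension $m-u$. Choose it by Lemma~\ref{lem:rigid}(ii) with $r=12$, and then choose $I$ inside the cube-zero ideal $I+\nn^3$ by Lemma~\ref{lem:chain}. This gives at most
$$p^{mD-12md+O(n^{3/2})}\le p^{m^2-12md+O(n^{3/2})}M\le p^{-2d^2}M$$
pairs $(f,I)$, because $d/4-1\le m\le d$. Hence $\fix(g)\le p^{-2d^2+O(n^{3/2})}M$. As $|G|\le p^{d^2}$, this proves \eqref{eq:fix}.
\end{proof}

\begin{theorem}\label{thm:rings}
Formula \eqref{eq:formula} holds as $n\to\infty$, uniformly in the prime $p$, and
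$$\log_pc(p^n)=\psi(n)+O(n),\qquad\text{where }\psi(n)=\tfrac2{27}n^3-\tfrac23n^2.$$
All but a fraction $O(p^{-n/6})$ of the rings of order $p^n$ are local, with residue field $\F_p$, with $\mm^3=0$, and of characteristic $p^3$.
\end{theorem}
\begin{proof}
By \eqref{eq:gauss}, a nonzero term of the sum in \eqref{eq:formula} is $p^{m(D-m)-d^2+d+O(1)}$. By \eqref{eq:cubic} with $N=n-1$, the sum is therefore $p^{\psi(n)+O(n)}$.

If $d\notin[0.6n,0.8n]$, then $mD\le0.072n^3+O(n^2)$, and $0.072<2/27$. These terms of the sum are negligible, and by \eqref{eq:crude} so are the corresponding rings. A local ring of order $p^n$ with residue field $\F_{p^j}$ has length $n/j$. By \eqref{eq:crude} and \eqref{eq:cubic}, at most $p^{n^3/54+O(n^{5/2})}$ local rings have $j\ge2$. Lemma~\ref{lem:classes} now proves the theorem for local rings.

In particular, there are at most $p^{\psi(n)+O(n)}$ local rings of order $p^n$ for every $n\ge1$; for bounded $n$ this follows from \eqref{eq:crude}. Any other ring of order $p^n$ is a product of local rings of orders $p^{n_i}$, for a partition of $n$ with at least two parts. We have $n^3-\sum n_i^3\ge n(n^2-\sum n_i^2)$ and $n^2-\sum n_i^2\ge2(n-1)$. So for large $n$,
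$$\psi(n)-\sum_i\psi(n_i)\ge\left(\tfrac2{27}n-\tfrac23\right)\Bigl(n^2-\sum_in_i^2\Bigr)\ge\tfrac4{27}n^2-O(n).$$
There are fewer than $2^n$ partitions, so the rings that are not local are negligible.
\end{proof}

\begin{corollary}\label{cor:conj}
Let $2^n\le x<2^{n+1}$. All but a fraction $O(x^{-1/6})$ of the rings of order at most $x$ have order $2^n$ and are local, with residue field $\F_2$, with $\mm^3=0$, and of characteristic $8$. In particular, \eqref{eq:conj} holds.
\end{corollary}
\begin{proof}
Let $N\le x$ with $N\ne2^n$, and write $N=2^{n-t}b$ with $b$ odd. Then $1\le t\le n$ and $\log b<t+1$. The function $c$ is multiplicative, and Theorem~\ref{thm:rings} and \eqref{eq:crude} give $\log_pc(p^k)\le\psi(k)+O(k)$ for all $p$ and $k$. Since $(\log3)^2>2$,
$$\log c(b)\le\frac2{27}\frac{(\log b)^3}{(\log3)^2}+O(\log b)\le\frac{n^2t}{27}+O(nt).$$
On the other hand, $\psi(n)-\psi(n-t)\ge\frac2{27}n^2t-O(nt)$. Hence $c(N)\le2^{-n^2/30}c(2^n)$ for large $n$. Sum over the fewer than $2^{n+1}$ values of $N$, and apply Theorem~\ref{thm:rings} with $p=2$.
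\end{proof}

\subsection{The dimension of the Hilbert scheme}
For $0\le e\le n-1$, put
$$\varphi_n(e)=(n-1-e)\left(\binom{e+1}2-(n-1-e)\right)-e(n-1).$$

\begin{theorem}\label{thm:hilb}
There is an $n_0$ such that, for all $n\ge n_0$, all $d\ge100n^{3/4}$ and every field $k$,
$$\dim\Hilb^n(\Aff^d_k)=dn+\max\{\varphi_n(e):0\le e\le\min(d,n-1)\}.$$
The subschemes that are not local and cube-zero form a set of strictly smaller dimension.
\end{theorem}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $H_{e,m}$ be the variety of ideals $I\subseteq\nn^2$ of $k[[x_1,\dots,x_e]]$ with $\lambda(I)=m$. Let $H'_{e,m}$ be the open subset of ideals that are not cube-zero. Both come from locally closed subschemes of a Grassmannian over $\Z$.

By the Lang--Weil estimates~\cite{LangWeil}, a nonempty scheme $X$ of finite type over $\F_p$ has dimension $\limsup\log_q|X(\F_q)|$, where $q$ runs through the powers of $p$. For a scheme of finite type over $\Z$, the dimension in characteristic $0$ equals the dimension in all but finitely many characteristics $p$. So Lemma~\ref{lem:chain} gives, over every $k$,
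\begin{equation}\label{eq:dim1}
\dim H_{e,m}\le m\left(\tbinom{e+1}2+m^{3/2}\right).
\end{equation}
If $e\ge32n^{3/4}$ and $m\le n$, then $m\le e^{4/3}/100$, and Theorem~\ref{thm:ideals} gives
\begin{equation}\label{eq:dim2}
\dim H'_{e,m}<\dim H_{e,m}=m\left(\tbinom{e+1}2-m\right).
\end{equation}

Consider subschemes of $\Aff^d$ that are supported at one point, with embedding dimension $e$ and length $l=1+e+m$. Some $e$ of the coordinates generate the local ring. Once they are chosen, the subscheme is given by its support, a point of $H_{e,m}$, and the images of the other $d-e$ translated coordinates in the maximal ideal. These subschemes therefore form a family of dimension
$$d+(d-e)(l-1)+\dim H_{e,m}=dl+\delta(e,m),\qquad\text{where }\delta(e,m)=\dim H_{e,m}-e(e+m).$$
For $l=n$, the cube-zero members form a family of dimension $dn+\varphi_n(e)$, provided $m\le\binom{e+1}2$. This proviso holds whenever $\varphi_n(e)>0$. Since
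\begin{equation}\label{eq:lower}
\varphi_n(\lfloor100n^{3/4}\rfloor)=(5000+o(1))n^{5/2},
\end{equation}
the lower bound in the theorem follows.

For the upper bound, fix the lengths $l_i=1+e_i+m_i$ and the embedding dimensions $e_i$ of the connected components of a subscheme. The resulting family has dimension at most $dn+\sum_i\delta_i$, where $\delta_i=\delta(e_i,m_i)$. Let $e=e_1$ be the largest $e_i$, and put $D=\binom{e+1}2$.

If $e<64n^{3/4}$, then \eqref{eq:dim1} gives $\sum\delta_i\le(2049+o(1))n^{5/2}$, which is less than \eqref{eq:lower}. So let $e\ge64n^{3/4}$. If there is only one component, \eqref{eq:dim2} finishes the proof. Otherwise put $m=n-1-e$. By \eqref{eq:dim2},
$$\varphi_n(e)-\delta_1=(m-m_1)(D-m-m_1-e)\ge(n-l_1)(D-3n).$$
It remains to check that $\delta_i<l_i(D-3n)$ for each $i\ge2$. If $e_i\le e/2$, then \eqref{eq:dim1} gives $\delta_i\le l_i(D/3+n^{3/2})$, which suffices. If $e_i>e/2$, then \eqref{eq:dim2} gives $\delta_i\le(l_i-e/2)D$, which suffices because $eD/2>3n^2$. Thus $\sum\delta_i<\varphi_n(e)$.
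\end{proof}

Let $\mathfrak B_n$ be the moduli space of rank-$n$ algebras with an ordered basis~\cite{Poonen}.

\begin{corollary}
For all sufficiently large $n$ and over every field,
$$\dim\mathfrak B_n=n^2+\max_{0\le e\le n-1}\varphi_n(e)=\tfrac2{27}n^3+\tfrac19n^2+O(n).$$
\end{corollary}
\begin{proof}
Consider based algebras together with an $n$-tuple of algebra generators. They form an open subset of $\mathfrak B_n\times\Aff^{n^2}$ that meets every fibre over $\mathfrak B_n$. They also form a $\GL_n$-torsor over $\Hilb^n(\Aff^n)$. Hence $\dim\mathfrak B_n=\dim\Hilb^n(\Aff^n)$. Apply Theorem~\ref{thm:hilb} with $d=n$, and then \eqref{eq:cubic}.
\end{proof}

\section{Some remaining problems}

\subsection{Fewer variables}
The formula of Theorem~\ref{thm:hilb} is false for large $n$ if $\sqrt n\le d\le\frac13n^{3/4}$. To see this, take $e=\lfloor\sqrt n\rfloor$ variables and put $t=n-\binom{e+2}2$. The ideals of colength $n$ between $\nn^4$ and $\nn^3$ form a Grassmannian of dimension
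$$t\left(\tbinom{e+2}3-t\right)=\left(\tfrac1{12}+o(1)\right)n^{5/2}.$$
The formula gives at most $(\frac1{18}+o(1))n^{5/2}$ in this range. So the transition lies between $\frac13n^{3/4}$ and $100n^{3/4}$. We have not located it more precisely, and we do not know whether algebras with $\mm^4=0$ give the largest component just below it.

\subsection{Small lengths}
Our arguments need $n$ to be very large, and we have made no attempt to optimise the constants. It would be interesting to know the least $n$ from which the formula for $\dim\mathfrak B_n$ holds.

\subsection{Mixed characteristic}
Stage~1 discards variables by passing to a subring, and the element $p$ cannot be discarded in this way. This is why case (ii) of Theorem~\ref{thm:ideals} has a stronger hypothesis than case (i). The weaker result is enough for counting finite rings. Does the theorem hold for every regular local ring with finite residue field as soon as $m$ is at most a small multiple of $d^{4/3}$?

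\end{document}
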